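# Spontaneous nematic order of spin-1 bosons on the square lattice at finite spin coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the antiferromagnetic spin-1 Bose-Hubbard model on the square lattice breaks spin rotation symmetry at zero temperature. The result holds for any hopping, any on-site repulsion and any chemical potential above the bottom of the band, provided the spin interaction is below a threshold that does not depend on the system size. It therefore applies to the superfluid and to both odd and even Mott insulators. The nematic order is almost saturated, and a quadratic Zeeman field on a fixed, finite set of sites is enough to orient it. The resulting polar state has a total energy within a constant of that of the ground state, which gives an upper bound on the Anderson tower of states. Reflection positivity is not used.

## Introduction

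Spin-1 atoms in the lowest band of an optical lattice are described by

$$
\mathcal H=-t\sum_{\langle x,y\rangle,\sigma}(a^\dagger_{x\sigma}a_{y\sigma}+\mathrm{H.c.})+\frac{U_0}{2}\sum_x n_x(n_x-1)+\frac{U_2}{2}\sum_x(\vec S_x^{\,2}-2n_x)-\mu N. \tag{1}
$$

Here $\sigma=0,\pm1$, the operators $n_x$ and $\vec S_x$ are the density and the spin at site $x$, and $N=\sum_x n_x$. We take $t,U_0,U_2>0$ on a periodic square lattice of $N_s$ sites, and denote the lowest eigenvalue of $\mathcal H$ by $E_0$. At $U_2=0$ the ground state is an $SU(3)$ ferromagnet [1,2]. For $U_2>0$ and even $N$ it is a singlet [2], and the question is whether order survives in the thermodynamic limit.

Mean-field theory predicts nematic order in the odd Mott lobes and in part of the even ones [3], and Monte Carlo simulations support this picture [4]. De Forges de Parny, Yang and Mila [5] derived an Anderson tower of states for $U_0=0$, to first order in $U_2/t$, and followed it numerically into the Mott phases on clusters of up to ten sites. They inferred nematic order from the fact that a polar state exceeds the ground-state energy per site by only $O(1/N_s)$. Their calculation sends $U_2$ to zero before $N_s$ goes to infinity, so it does not control the Goldstone modes at a fixed $U_2>0$.

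On the rigorous side, polar order is known in a sufficiently strong quadratic Zeeman field [6]. Reflection positivity gives nematic order for the bilinear-biquadratic spin model in three or more dimensions [7,8], in a range that corresponds to $U_2\ge U_0/4$ deep in the first Mott lobe. It does not apply to Eq. (1). Continuous symmetry breaking has recently been established for several models that lack reflection positivity: the Heisenberg ferromagnet in $d\ge3$ [9], the dilute three-dimensional Bose gas [10], and the half-filled Hubbard model [11]. None of these results covers spinor bosons.

In this Letter, we prove the conclusion of Ref. [5] with the limits taken in the physical order, and for every $U_0>0$. Let $N_\perp(A)$ count the bosons with $\sigma=\pm1$ in a set $A$, and let $N_\perp$ be their total number. A rotation-invariant state has $\langle N_\perp\rangle=2N/3$, whereas a perfect polar state has $N_\perp=0$. The main result is the following.

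*Fix $t>0$, $U_0>0$, $\mu>-4t$ and $\epsilon>0$. There are positive constants $U_2^*$, $h$, $C$ and an integer $R$ with the following property. Let $0<U_2\le U_2^*$, let the side of the lattice be $n_*R$ with $n_*\ge100$ an integer, and let $\Lambda_0$ be one square of $R\times R$ sites. Then*

$$
H=\mathcal H+hN_\perp(\Lambda_0) \tag{2}
$$

*has a ground state $\Phi$, with a definite particle number $N$, such that*

$$
\langle\Phi|N_\perp|\Phi\rangle\le\epsilon N,\qquad \langle\Phi|\mathcal H|\Phi\rangle\le E_0+C. \tag{3}
$$

None of the constants depends on $N_s$. A local pinning field, of the kind used to detect order in simulations [12], thus orients the entire system. The density lies between two positive constants $\rho_\pm$ that depend only on $t$, $U_0$ and $\mu$.

The first consequence is spontaneous symmetry breaking. Using $\Phi$ as a trial state shows that every ground state of $\mathcal H+qN_\perp$ obeys $q\langle N_\perp\rangle\le C+q\epsilon\rho_+N_s$. Its density is also at least $\rho_-$, so

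$$
\limsup_{q\to0^+}\ \limsup_{N_s\to\infty}\ \frac{\langle N_\perp\rangle}{\langle N\rangle}\le\frac{\rho_+}{\rho_-}\,\epsilon . \tag{4}
$$

The spontaneous nematic order is therefore nonzero at small fixed $U_2$, and it saturates as $U_2\to0$. No assumption is made about condensation or about a charge gap. In particular, Eq. (4) holds for chemical potentials in the Mott lobe with two bosons per site, at any fixed $t>0$, although this lobe is a product of singlets at $t=0$.

The second consequence concerns the spectrum of $\mathcal H$ without any field. For the particle number $N$ of $\Phi$, let $E(S)$ be the lowest energy with total spin $S$. If $\epsilon\le10^{-4}$, then

$$
E(S)-E_0\le C'\left(1+\frac{S^2}{N_s}\right)\qquad\text{for } N-S \text{ even},\ S\le N/8, \tag{5}
$$

with $C'$ independent of $N_s$. At least of order $\sqrt{N_s}$ multiplets thus lie in an energy window of fixed width.

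Let us now describe the proof, which is given in full in the Supplemental Material. In imaginary time the bosons form loops [8,13,14]. Lines that reach the field have $\sigma=0$, and the closed loops carry all of $N_\perp$. Once the closed loops are fixed and the other lines are oriented, a line behaves on average as a random walk, which is transient in $2+1$ dimensions. This reduction by a determinant identity, and the use of sparse test sets, are taken from the work on the ferromagnet [9]. The identity is related to the enumeration of Eulerian circuits [15].

Three further ingredients are needed. First, the stable polynomials used in Ref. [9] belong to spin 1/2. We replace them by an elementary exponential bound, similar in spirit to Liggett's comparison inequality [16], which is strong enough to absorb the loop weight 3. Second, we show that the spin state is uniform on a large fixed scale, whatever the charge degrees of freedom do. Third, closed loops could form walls that trap the walk. We exclude them with a variant of the embedded trees of percolation theory [17], in which every leaf is reached from the ordered side of the wall.

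In summary, the nematic order proposed in Ref. [5] holds in the thermodynamic limit at finite couplings, on both sides of the Mott transition. The result has three limitations. The threshold $U_2^*$ is not quantitative, so the singlet-nematic transition is not located. Order is proved in the sense of Eqs. (3) and (4), rather than for the correlations of the finite-size singlet. Finally, Eq. (5) contains an additive constant, so the $1/N_s$ spacing of the lowest levels remains unproved at finite $U_2$.

---

# Supplemental Material

## I. Loop representation of the model

### A. Notation and scales

We set $t=1$ and assume $U_2\le1$. Let $E_h$ be the ground-state energy of $H$, and put $G=H-E_h\ge0$. The parameters are chosen in the following order: a small $\delta\le1/20$, a large $K$, a small $p$, a large $m$, a large $L$, and finally a small $U_2$. Constants $C,c$ depend at most on $U_0,\mu,\delta$, and $C_K$ may also depend on $K$.

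Let $M$ be the multiple of $3L$ nearest to $\exp(L^{3/2})$, and set

$$R=ML,\qquad h=M^{-3/2},\qquad s=L^{-25}.$$

We write $A\lesssim B$ for $A\le M^{o(1)}B$ as $L\to\infty$. Thus $e^{CL\log L}\lesssim1$, whereas $e^{-cL^{7/4}}$ is smaller than every power of $1/M$.

Space is divided into *boxes* of side $L$ and *squares* of side $R$, one of which is $\Lambda_0$. Imaginary time is divided into *slabs* of length $s$. A *sweep* consists of $9L^2$ slabs, a *period* of $L^2$ sweeps, and an *epoch* of $\lfloor M/L^6\rfloor$ periods. An epoch lasts $M^{1-o(1)}$. A *cell* $c$ is a square times an epoch, and $c^+$ is the $5\times5\times5$ array of cells centered on it. The cells above $\Lambda_0$ form the *column*.

### B. Bounds on the density

Emptying a set $A$ of sites cannot bring the energy below $E_h$. Hence $G$ is at least the sum of the terms of $H$ that touch $A$. If $A'$ consists of $A$ and its neighbors, this gives

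$$\sum_A n_x^2\le CG+C|A'|+\tfrac12\sum_{A'}n_x^2 .$$

Iteration yields $\sum_An_x^2\le C(G+|A|)$. Integrating over level sets, we obtain for any weights $\omega_x\ge0$

$$\sum_x\omega_xn_x^2\le C(\max\omega)\,G+C\sum_x\omega_x. \tag{S1}$$

For a lower bound, displace $a_{x0}\to a_{x0}+e^{i\varphi}f_x$ and average over $\varphi$. Take $f$ to be a smooth bump of small fixed height in each box of some family. For large $L$, the one-body energy falls by at least $(\mu+4)\|f\|^2/2$. The interaction rises by at most $C\sum_x(f_x^2n_x+f_x^4)$, and the field term is unchanged. The variational principle gives

$$G\ge C_0\sum_b(4\rho_0L^2-N_b) \tag{S2}$$

for any family of boxes $b$, with occupations $N_b$ and constants $C_0,\rho_0>0$.

Both bounds hold for any nonnegative quadratic Zeeman field, with constants depending only on $U_0$ and $\mu$. They supply the constants $\rho_\pm$ of the main text.

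### C. Loops and strands

Let $|1\rangle,|2\rangle,|3\rangle$ be the Cartesian spin states, with $|3\rangle$ the state $\sigma=0$. Two bosons $i,j$ on the same site interact through $U_0+U_2-U_2Q_{ij}$, where $Q=\sum_{\alpha,\beta}|\alpha\alpha\rangle\langle\beta\beta|$. The field is $h(1-|3\rangle\langle3|)$ for each boson in $\Lambda_0$.

Fix a particle number that attains $E_h$. Expand $\mathrm{Tr}\,e^{-\beta H}$ in paths, inserting the symmetrizer between slabs. All weights are positive. Besides jumps, there are two kinds of events:

- A *bar*, of weight $U_2\,d\tau$, joins the past legs of two particles on the same site, and also joins their future legs.
- A *pin*, of weight $h\,d\tau$, cuts a line in $\Lambda_0$.

The lines form closed loops, each of weight 3, and *strands* from pin to pin, each of weight 1. Orient every loop and strand by an independent fair coin. A particle has *type* $\circ$ if it lies on a closed loop. Otherwise it has type $\uparrow$ or $\downarrow$, according to its orientation in time. Then $\langle N_\perp\rangle$ is $2/3$ of the mean number of particles of type $\circ$.

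We also use the *colors* $|o\rangle=|1\rangle$ and $|\pm\rangle=(|3\rangle\pm i|2\rangle)/\sqrt2$. In this basis,

$$\sum_\alpha|\alpha\alpha\rangle=|oo\rangle+|{+-}\rangle+|{-+}\rangle,\qquad |3\rangle=(|+\rangle+|-\rangle)/\sqrt2 .$$

The colored path integral is therefore obtained by giving each closed loop the color $o$ with probability $1/3$, and coloring all other lines by their orientation.

All events below lie in a bounded time window, and we take $\beta\to\infty$ at fixed lattice size. Suppose that a positive factor in the path integral replaces $H$ by a self-adjoint $H(\tau)\ge E_h-a(\tau)$ within that window. Its expectation is then at most $\exp\int a(\tau)\,d\tau$. By Eq. (S1), any space-time set $A$ of volume $|A|$ satisfies

$$\mathbb E\,e^{\int_An+\#\{\text{jumps and pins in }A\}}\le e^{C|A|},\qquad \mathbb E\,(c/U_2)^{\#\{\text{bars in }A\}}\le e^{C|A|}. \tag{S3}$$

### D. Exchange of nearby particles

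A *block* $D$ is a $3\times3$ array of boxes, and $D^+$ is the concentric array of $(2L+3)^2$ boxes. The centers fall into $9L^2$ classes modulo $3L$. We assign one class to each slab of a sweep, so that the sets $D^+$ used in a given slab are disjoint.

A particle is *mobile* in such a block if it starts the slab in $D$, stays in $D^+$, and meets no bar or pin. The block is *active* if at most $2L^6$ particles visit $D^+$ during the slab.

Integrate over the mobile paths of the active blocks, keeping fixed their sets of initial and final points and all other paths. This gives a factor $W_D(\pi)$ for each block, where $\pi$ matches the initial points to the final points. The loop weight depends on the mobile paths only through the matchings.

The free weight of a path in $D^+$ with displacement $(\pm a,\pm b)$ is $s^{a+b}/(a!\,b!)$, up to a bounded factor. The potential felt by two given particles also contributes a bounded factor, since $sL^6\ll1$. Exchanging their initial points changes each displacement by at most $6L$. Hence, for every transposition $T$,

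$$W_D(\pi T)\ge r\,W_D(\pi),\qquad r=e^{-CL\log L}. \tag{S4}$$

Put $\gamma=r/(40L^{12})$, so that $1/\gamma\lesssim1$. In the group algebra, consider

$$g_1=\exp\Big[-\gamma\sum_{i<j}(1-T_{ij})\Big],\qquad g_2=\prod_{i<j}(1-\gamma+\gamma T_{ij}).$$

For either choice of $g$,

$$W_D=W_D'*g\qquad\text{with } W_D'\ge0. \tag{S5}$$

To see this, use the submultiplicative norm $\|g\|=\sum_\pi|g(\pi)|r^{-|\pi|}$, where $|\pi|$ is the least number of transpositions in $\pi$. We have $\|g-1\|\le1/3$, so $\|g^{-1}-1\|\le1/2$. Equation (S4) then gives $W_D*g^{-1}\ge W_D/2$. The same argument applies if only exchanges within prescribed groups of particles are allowed.

## II. Uniformity of the spin state within a cell

A *core* is a $5\times5$ array of squares, and its *center* is the middle $3\times3$ array. For a core, let $V$ be the projector onto the colored configurations with two properties:

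- Every box of the core contains between $\rho_0L^2$ and $L^3$ particles.
- The fraction of some color in some box of the center differs by at least $\zeta=\delta/120$ from its fraction in a fixed box $b_0$ of the center.

We show that, for any $k$ disjoint cores,

$$M^{-1/2}\sum_{\rm cores}V\le G+3M^{-2}k, \tag{S6}$$

and also that

$$hN_\perp(\Lambda_0)\le G+M^{-2}. \tag{S7}$$

### A. Energy cost of a spin texture

The square lattice is recurrent. There is therefore a finitely supported function with values in $[0,\pi/2]$, equal to $\pi/2$ on one core, whose squared gradients sum to at most $M^{-3}$. Let $\theta_x$ be the maximum of its translates to the $k$ cores and their periodic images, and let $\Omega$ be the support of $\theta$. The ratio $|\Omega|/k$ is bounded independently of the lattice size and of $U_2$.

Attach to each particle at $x$ the auxiliary state $\cos\theta_x|\text{visible}\rangle+\sin\theta_x|\text{hidden}\rangle$. This defines an isometry $\mathcal V$ into a space in which hidden particles stay in $\Omega$ and visible particles stay outside the cores.

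Let $\tilde H$ act on this space as $H$ does, with hopping that preserves the auxiliary state, but with no bars in $\Omega$ and no field on hidden particles. The isometry multiplies each hopping amplitude by $\cos(\theta_x-\theta_y)$, and $Q\le3$. Thus

$$H\ge\mathcal V^\dagger(\tilde H-\Xi)\mathcal V,\qquad \Xi=\sum_x\sum_{y\sim x}(\theta_x-\theta_y)^2n_x+\tfrac32U_2\sum_{x\in\Omega}n_x^2. \tag{S8}$$

For small $U_2$, Eq. (S1) gives $\Xi\le G/2+M^{-2}k$ on the original space.

The colors of hidden particles are conserved labels in $\tilde H$. Let $\hat H$ be the model with these labels erased. The ground-state energies obey

$$E(\tilde H)\ge E(\hat H)\ge E(H). \tag{S9}$$

For the first inequality, work in the Cartesian basis and replace the wave function by its norm over the hidden colors. For the second, identify hidden particles with particles in state $|3\rangle$, adding the squared amplitudes of the configurations that are identified. By the Cauchy-Schwarz inequality, neither operation raises an off-diagonal energy. The diagonal energies are unchanged, and restoring the bars only lowers the energy of a nonnegative wave function.

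Equation (S9) remains valid if all three models receive the same spin-independent potential or the same increased hopping amplitudes.

Now take a single core containing $\Lambda_0$. The field term discarded in Eq. (S8) is then exactly $hN_\perp(\Lambda_0)$. Retaining it and using Eq. (S9) proves Eq. (S7).

Next, return to $k$ cores. Put $\mathcal D_D=\sum_{i<j\in D}(1-T_{ij})$, where $T_{ij}$ exchanges the colors of two particles in $D$. Let $\chi_D$ indicate that $D^+$ contains at most $L^6$ particles. Define $B=(\gamma/s)\sum_D\chi_D\mathcal D_D$, summing over the blocks of one class whose middle box lies in the center of a core. Segal's inequality [18] states that

$$\|e^{-s(\tilde H-\Xi-B)}\|\le\|e^{-s(\tilde H-\Xi)}e^{sB}\|.$$

Expand the right-hand side in paths, and consider a block with $\chi_D=1$. Suppose that no particle from $D$ leaves $D^+$ and that at most $L^2$ particles enter $D^+$. The block is then active, all its particles are mobile, and the factor $g_1$ of Eq. (S5) cancels $e^{\gamma\mathcal D_D}$. Otherwise the number $J_D$ of jumps touching $D^+$ is at least $L^2$, and we use $\|e^{\gamma\mathcal D_D}\|\le2$.

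What remains acts on the hidden colors by permutations. The norm is therefore bounded by that of the path integral for $\hat H-\Xi$ with the extra weight $\prod_D(1+e^{J_D-L^2})$.

Expand this product. Each factor $e^{J_D}$ multiplies $O(L^4)$ hopping amplitudes by $e$. By Eqs. (S9) and (S1), it lowers the bound on the energy by at most $CL^4\le1/s$. The norm is thus at most

$$e^{-s(E_h-M^{-2}k)}\prod_D(1+e^{1-L^2}).$$

Together with Eq. (S8), this gives $B\le G+2M^{-2}k$. Averaging over the classes, we find

$$\frac{\gamma}{9L^2s}\sum_D\chi_D\mathcal D_D\le G+2M^{-2}k, \tag{S10}$$

where the sum now includes every block whose middle box lies in a center.

### B. Bound on the color fluctuations

Fix positions that satisfy the density condition of $V$ in one core, so that all its $\chi_D$ equal 1. Let $\psi$ be a normalized color wave function and put $\mathcal D=\sum_D\langle\mathcal D_D\rangle$. We may assume $\psi\ge0$, since taking the modulus lowers $\mathcal D$ and preserves $\langle V\rangle$.

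Fix a color and a sign. Let $\eta_i$ be that sign times the indicator that particle $i$ has that color. Let $\Delta_b$ be the mean of $\eta$ in box $b$ minus its mean in $b_0$.

On the grid of boxes in the center, the unit electrical current $I_b$ from $b$ to $b_0$ satisfies $|I_b(e)|\le1$ and $\sum_eI_b(e)^2\le C\log M$. We have

$$\Delta_b=\sum_eI_b(e)\,\overline{(\eta_i-\eta_j)},$$

where the bar averages over particles $i,j$ in the two boxes joined by $e$. For a small constant $c_1$, define

$$w_b=\frac{e^{c_1L^2(\Delta_b-\zeta)}}{1+\sum_{b'}e^{c_1L^2(\Delta_{b'}-\zeta)}},\qquad w=\sum_bw_b .$$

Then $w\ge1/2$ whenever some $\Delta_b\ge\zeta$, and

$$\sum_b\Delta_bw_b\ge\zeta w/2-CM^2e^{-c_1\zeta L^2/2}. \tag{S11}$$

An exchange across $e$ changes $\Delta_b$ by at most $C/L^2$, and only if $e$ touches $b$ or $b_0$. Writing a prime for the exchanged configuration, we get

$$|w_b-w_b'|\le Cc_1w_b\Big(\mathbf 1_{\{e\text{ touches }b\text{ or }b_0\}}+\sum_{b'\in e}w_{b'}\Big).$$

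The sum of the right-hand side over $e$ is at most $Cc_1w_b$. Since $\eta_i-\eta_j$ is odd under the exchange, summation over color configurations gives

$$\big|\langle(\eta_i-\eta_j)w_b\rangle\big|\le\langle|w_b-w_b'|\rangle+C\sum_{\rm colors}w_b\,\psi\,|\psi-\psi'|.$$

Moreover, $\sum_e(\sum_b|I_b(e)|w_b)^2\le Cw\log M$. The Cauchy-Schwarz inequality yields

$$\Big\langle\sum_b\Delta_bw_b\Big\rangle\le Cc_1\langle w\rangle+C\sqrt{\langle w\rangle\,\mathcal D\log M}.$$

Choose $c_1$ so that $Cc_1\le\zeta/4$, compare with Eq. (S11), and sum over colors and signs. The result is $\langle V\rangle\le C\mathcal D\log M+M^{-2}$. Equation (S6) now follows from Eq. (S10).

### C. Regular cells

A cell $c$ is *regular* if it satisfies the following conditions.

1. Every box contains between $\rho_0L^2$ and $L^3$ particles throughout $c^+$.
2. In each period of $c^+$, every $L^9\times L^9$ region meeting $c^+$ contains fewer than $L^{7/4}$ jumps and pins.
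3. There are no bars and at most $M^{7/4}$ pins in $c^+$.
4. If $c$ is in the column, then for each period of $c$ and each type $\uparrow,\downarrow$, some line in $\Lambda_0$ starts the period with that type, makes no jump, and meets its first pin in the second half of the period.
5. At 99% of the times in $c^+$, the type fractions of all boxes in the center agree within $\delta/10$.

For large $L$ and then small $U_2$, any $k$ cells at mutual distances at least 20 satisfy

$$\mathbb P(\text{all }k\text{ cells are irregular})\le p^k. \tag{S12}$$

At least $k/5$ of the cells have the same first violated condition, so we may treat the conditions separately. Specifying a box, region or period in a cell costs a factor $M^C$.

*Conditions 1 to 3.* By Eq. (S2), the mean of $N_b$ over a unit time interval is below $2\rho_0L^2$ with probability at most $e^{-cL^2}$. By Eq. (S3), the same bound holds for a mean above $L^3/2$, and for $\rho_0L^2$ crossings of the boundary of $b$. These bounds multiply over separated cells, which settles condition 1. Equation (S3) also gives a factor $e^{C-L^{7/4}}$ per cell for condition 2, and a factor $CU_2e^{C|c^+|}$ for a bar. For the pins, see the next paragraph.

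*Condition 4.* Adding a pin multiplies the loop weight by 1 or $1/3$. Conditionally on everything else, the pins in any region therefore lie stochastically between Poisson processes of rates $h/3$ and $h$. The upper process has mean $\lesssim M^{3/2}$ in $c^+$, which gives the pin bound of condition 3.

Now condition on the paths and on the pins in the first half of each specified period. Conditions 1 to 3 leave at least $M^2$ lines in $\Lambda_0$ with no jump and no such pin. At least $M^{1/4}$ of them are pinned in the second half, except with a probability that costs $e^{-M^{1/4}}$ per cell. A strand has only two ends. For a prescribed type to be missing in $k'$ such cells, at least $k'M^{1/4}/2$ independent coins must take prescribed values.

*Condition 5.* Given the types, the mean color fractions in a box are $f^\circ/3$ and $f^{\uparrow,\downarrow}+f^\circ/3$, where $f$ denotes the type fractions. At a time when two boxes disagree, some mean color fraction differs by at least $\delta/30$. Under condition 1, $V=1$ then has conditional probability at least $\delta/60$. Equation (S6) gives

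$$\mathbb E\exp\Big(M^{-1/2}\sum_c\int_{c^+}V\,d\tau\Big)\le e^k.$$

By conditional Jensen's inequality, failure of condition 5 costs $\exp(-M^{1/2-o(1)})$ per cell. This completes the proof of Eq. (S12).

Let $f_c$ be the type fractions in the square of $c$ at its initial time, and put

$$u_c=\max\big(f_c^\circ,\ |f_c^\uparrow-f_c^\downarrow|\big).$$

A regular cell is *good* if $u_c\le\delta$ and *open* if $u_c\le2\delta$. Any cell that is not good is *bad*. A period is *uniform* if it contains one of the times in condition 5.

By conditions 1 to 3, the fractions in a square change by $o(1)$ throughout $c^+$, and those in a box change by $o(1)$ during a period. Two facts follow:

- A regular cell adjacent to a good cell is open.
- In a uniform period of an open cell, each box of the center contains at least $\rho_0L^2/4$ lines of each type $\uparrow,\downarrow$ that neither jump nor meet a pin.

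Finally, fix a cell of the column as the origin. Equation (S7) gives $\langle N_\perp(\Lambda_0)\rangle\le M^{-1/2}$. Within $\Lambda_0$, one has the operator bound $(N_+-N_-)^2\le4N(N_\perp+1)$, and $N\ge\rho_0R^2$ if the cell is regular. Markov's inequality gives

$$\mathbb P(\text{the origin is bad})\le2p. \tag{S13}$$

## III. Random walk along the lines

### A. Networks without cycles

Consider a finite directed network whose vertices are *switches* with two incoming and two outgoing edges. Each switch is crossed or uncrossed independently, with a given probability. A *source* is an edge with no predecessor, and a *sink* is an edge with no successor. Let $\mathbb E_0$ denote expectation conditioned on the absence of closed cycles, an event assumed to have positive probability.

Fix a set of sources and a set of sinks, and let $Y$ count the routes from the first set to the second. We show that $\mathbb E_0Y$ can be computed with a Markov walk, and that

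$$\mathbb E_0\,2^Y\le\exp(\mathbb E_0Y). \tag{S14}$$

Let $P$ be the transition matrix, on edges, of the walk that makes a fresh choice at each visit to a switch. Changing one switch probability changes $P$ by a matrix of rank one. The determinant and the adjugate of $1-P$ are therefore affine in each probability, and equal their averages over deterministic settings.

For a deterministic setting, the determinant is 1 if there is no cycle and 0 otherwise. If there is a cycle, the rows of the adjugate indexed by sources also vanish. Consequently, with $\Gamma=(1-P)^{-1}$, the entry $\Gamma(x,e)$ is the conditional probability that the route from source $x$ contains $e$. In particular, $\sum_x\Gamma(x,e)=1$ when the sum runs over all sources.

Let $v_x$ be the probability that the route from $x$ ends in a chosen sink. Take a chosen source $x$ that enters a switch, and let $e$ be the other incoming edge. Reveal this switch and merge the edges it joins. The result is a network of the same kind.

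By the resolvent identity, the change of $v_y$ at each source $y$ is a common multiple of $\Gamma(y,x)-\Gamma(y,e)=\delta_{yx}-\Gamma(y,e)$. Thus $v_x$ changes by an amount $\Delta$ of mean zero, and every other $v_y$ changes by $-a_y\Delta$, with fixed $a_y\ge0$ and $\sum_ya_y\le1$.

The product $\prod_y(1+v_y)$ over the chosen sources is therefore multiplied by at most

$$\frac{1+v_x+\Delta}{1+v_x}\,e^{-b\Delta},\qquad b=\sum_{y\ne x}\frac{a_y}{1+v_y}\le1.$$

This function of $\Delta$ is concave wherever $b(1+v_x+\Delta)\le2$, which includes all possible values. Its expectation is thus at most 1. We repeat the operation until all the chosen routes are known. The product is then $2^Y$, which proves Eq. (S14).

### B. Application to the loops

Fix $k$ cells at mutual distances at least 20. In each one, sample $m$ particles uniformly without replacement at the initial time, or all of them if there are fewer. Let $Y$ count the sample points from which the oriented line reaches a sample point, possibly the same one, before a pin.

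Condition on the data of Sec. I D, on the closed loops that avoid the sample, and on the orientation of every other line. In each active block, only the matchings among upward particles and among downward particles remain free. Apply Eq. (S5) with $g_2$ within these two groups, and condition also on the permutations distributed according to $W_D'$.

We obtain a network of switches, each of probability $\gamma$. Its sources and sinks are the ends of the lines at pins and sample points. It has no cycles, since every remaining closed loop contains a sample point.

The number of strands is fixed, and an oriented closed loop has weight $3/2$. The conditional law is therefore that of Sec. III A, reweighted by $(3/2)^\kappa$, where $\kappa$ is the number of sampled closed loops. Since $0\le\kappa\le Y$, Eq. (S14) gives

$$\mathbb P(Y\ge y,\ \mathbb E_0Y\le A)\le(3/4)^y\,e^A. \tag{S15}$$

### C. Conductance of open cells

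For a real function $F$ on the edges, define

$$\mathcal E=\langle F,(1-P)F\rangle=\tfrac12\sum_{e,e'}P(e,e')[F(e)-F(e')]^2+\tfrac12\sum_{\rm sources}F^2+\tfrac12\sum_{\rm sinks}F^2 .$$

Let $\mathcal E_c$ be the contribution from $c^+$, and let $\mathcal E_{c,a}$ be its part in period $a$. Fix one orientation. We construct numbers $F(c)$ for the open cells such that

$$
\begin{aligned}
|F(e)-F(c)|^2&\lesssim\mathcal E_{c,a}+\mathcal E_c/M,\\
|F(c)-F(c')|^2&\lesssim(\mathcal E_c+\mathcal E_{c'})/M&&\text{for adjacent cells},\\
F(c)^2&\lesssim\mathcal E_c/M&&\text{in the column}.
\end{aligned}\tag{S16}
$$

In the first line, $e$ is any edge of this orientation at a switch in the center during a uniform period $a$.

All the relevant blocks are active, by conditions 1 and 2. Within one block, any two edges of the same orientation are joined with resistance $\lesssim1$. During a uniform period, every box contains a stationary line of this orientation, and the stationary lines of adjacent boxes pass through a common block. The grid of boxes has resistance $O(\log M)$. Hence the squared oscillation of $F$ over these edges in period $a$ is $\lesssim\mathcal E_{c,a}$.

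Between two uniform periods, at least $M^2$ lines of this orientation stay in the center and avoid pins and sample points. Each passes through $\lesssim M$ blocks, and each block contains $\lesssim1$ lines. Along at least one such line, the squared change of $F$ is therefore $\lesssim M\mathcal E_c/M^2$.

Define $F(c)$ to be one of the values in the uniform period of least energy. This proves the first line of Eq. (S16). Adjacent cells share $M^{1-o(1)}$ uniform periods, and choosing one of small energy proves the second. For the third, condition 4 connects a switch to a source or a sink in every uniform period of $c$.

We next express $\mathbb E_0Y$ in a form suited to these bounds. Suppose that all the sampled cells are open. From each sample point, run the Markov walk and stop it just before its first switch in a random period. Choose this period uniformly among the uniform periods of the adjacent epoch, in the direction of motion.

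There are no bars, so the walk is monotone in time. It moves at most $3L^2$ per slab, so it stays in the center. By condition 2, every line has a sweep without jumps in each period. The walk therefore meets a switch in the chosen period unless it has been killed at a pin.

Let $\nu$ be the sum of the stopping distributions over the sample, and define $\nu'$ in the same way with the reversed walk $P^T$. The edges used by the forward and reversed walks are disjoint: within one cell, they have opposite orientations or lie on opposite sides of the sampling time. The Markov property gives

$$\mathbb E_0Y=\langle\nu,\Gamma\nu'\rangle. \tag{S17}$$

Each stopping distribution has mass $\lesssim1/M$ per period. By Eq. (S16),

$$|\langle\nu,F\rangle|+|\langle\nu',F\rangle|\lesssim m\sum_{\text{orientations}}\ \sum_{c\text{ sampled}}\Big(|F(c)|+\sqrt{\mathcal E_c/M}\Big). \tag{S18}$$

Finally, suppose that the left-hand side is at most $\sqrt{A\mathcal E}$ for every $F$. Taking $F=\Gamma\nu'$ gives $\mathcal E=\langle F,\nu'\rangle$, so $\mathcal E\le A$. Equation (S17) then gives $\mathbb E_0Y\le A$.

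## IV. Propagation of the order to all scales

### A. Trees of bad cells

Lift the lattice of cells to $\mathbb Z^3$, with distances in the maximum norm. Put $K_i=K(i+1)$, $\ell_0=1$ and $\ell_{i+1}=K_i\ell_i$. Tile the lattice by nested cubes of side $\ell_i$, called cubes of level $i$.

For a cube $Q$, let $Q^*$ be its $3\times3\times3$ enlargement. A cube $Q$ of level $i+1$ is *bad* if $Q^*$ contains two bad cubes of level $i$ at distance at least $100\ell_i$. Otherwise it is *good*, and the bad subcubes of $Q^*$ lie in a single cubic *hole* of side $100\ell_i$.

Let $J$ be the largest level with $20\ell_J\le n_*$. Put $r_j=3\ell_{j+1}$ for $j<J$, and $r_J=n_*$. We call it a *failure* if, for some $j\le J$, a cube of level $j$ within distance $r_j$ of the origin is bad.

Suppose that a failure occurs while the origin is good, and let $j$ be the least failing level. We construct a set $\mathcal T$ of $2^j$ bad cells, at mutual distances at least 20 on the torus. Each $c\in\mathcal T$ has a good neighbor $\tilde c$, and every function $F$ on the good cells satisfies

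$$\sum_{c\in\mathcal T}|F(\tilde c)|\le C_K\sqrt{|\mathcal T|\,\mathcal D_0},\qquad \mathcal D_0=\sum_{c\sim c'}|F(c)-F(c')|^2+\sum_{c\in\text{column}}F(c)^2. \tag{S19}$$

The sums in $\mathcal D_0$ run over good cells within distance $3n_*$ of the origin.

*Coarse graining.* For a good cube, define $F(Q)$ recursively as a median over its good subcubes. For $i\ge1$, let $\mathcal D_i$ be the sum of the squared differences between adjacent good cubes of level $i$, within distance $3n_*-10\ell_i$ of the origin.

For a good cube of level $i+1$, the region $Q^*$ minus its hole has Poincaré constant at most $CK_i^2$, because the hole requires only bounded detours. It contains of order $K_i^3$ subcubes. By Chebyshev's inequality, the medians of $Q$ and of its good neighbors have squared differences at most $C/K_i$ times the level-$i$ energy in $Q^*$. Hence

$$\mathcal D_{i+1}\le(C/K_i)\,\mathcal D_i. \tag{S20}$$

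*Construction of the tree.* A *node* is a good cube $Q$ together with an adjacent bad cube $Q'$ of the same level. By the minimality of $j$, the level-$j$ cube $Q_0$ at the origin is good. Walk from $Q_0$ toward a bad cube and stop at the first bad cube encountered. The last step of this path, whose length is at most $CK_j$, is the root node.

At a node of level $i\ge1$, the enlargement of $Q'$ contains two bad subcubes at distance at least 100, in units of $\ell_{i-1}$. Start at a subcube of $Q$ outside its hole and walk toward one of them. Stop at the first bad subcube $z$. The last step is the first child node.

One of the two targets is at distance at least 50 from $z$. Walk toward it from another subcube of $Q$ outside the hole, staying at distance at least 50 from $z$. The first bad subcube encountered gives the second child. Both paths can be chosen with length at most $CK_{i-1}$, inside the $5\times5\times5$ enlargement of $Q'$.

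The bad cells of the leaves form $\mathcal T$. All descendants of a level-$i$ node stay within $3\ell_i$ of its bad cube. Nodes of the same level are therefore at least $40\ell_i$ apart. The tree has diameter at most $7\ell_j<n_*/2$, so its leaves are also separated on the torus.

There are at most $(CK_j)^3$ choices for the root and $(CK_{i-1})^6$ choices at each node of level $i$. Since $\sum_i2^{-i}\log K_i$ converges, there are at most $C_K^{2^j}$ possible sets $\mathcal T$.

*Derivation of Eq. (S19).* The good cube of a child is connected to the part of $Q$ outside the hole by a path of good subcubes. Its value therefore differs from $F(Q)$ by at most the square root of $CK_{i-1}$ times the local level-$(i-1)$ energy. These local regions are disjoint for the $2^{j-i}$ nodes of level $i$. By the Cauchy-Schwarz inequality and Eq. (S20),

$$\sum_{c\in\mathcal T}|F(\tilde c)-F(Q_0)|\le2^j\sqrt{CK_j\mathcal D_j}+\sum_{i=1}^j2^i\,2^{(j-i)/2}\sqrt{CK_{i-1}\mathcal D_{i-1}}\le C_K2^{j/2}\sqrt{\mathcal D_0}.$$

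To bound $F(Q_0)$, build a second binary tree inside $Q_0$. At each step choose two subcubes that meet the column, lie outside the hole, and are at least 50 apart. Its leaves are $2^j$ good cells of the column, and the same estimate applies to them. Their values are controlled by the second term of $\mathcal D_0$. Thus $2^j|F(Q_0)|\le C_K2^{j/2}\sqrt{\mathcal D_0}$, which proves Eq. (S19).

### B. Probability of a tree

Fix a possible set $\mathcal T$. If it is produced by the construction, it has a subset $\mathcal T'$ of $k\ge|\mathcal T|/2$ cells that are either all irregular or all regular. The first case has probability at most $p^k$, by Eq. (S12).

In the second case the cells are open, since they have good neighbors, and they satisfy $u_c>\delta$. Sample them as in Sec. III B. Equation (S16) gives $\mathcal D_0\lesssim\mathcal E/M$ for each orientation. Equations (S16), (S18) and (S19) then give

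$$\mathbb E_0Y\lesssim C_Km^2k/M .$$

For large $L$ we thus have $\mathbb E_0Y\le k$, whatever the sample. By Eq. (S15), this case occurs together with $Y\ge\delta mk/8$ with probability at most $e^k(3/4)^{\delta mk/8}$.

It remains to consider $Y<\delta mk/8$. In each cell, one of the three functions $\mathbf 1_\circ$ and $\pm(\mathbf 1_\uparrow-\mathbf 1_\downarrow)$ has mean greater than $\delta$. Fix one of the $3^k$ choices. By Hoeffding's inequality for sampling without replacement [19], the sum over the sample is at least $\delta mk/2$, except with probability $e^{-\delta^2mk/8}$.

At most $2Y$ sample points lie on closed loops or share a strand with another sample point. The other points must therefore contribute at least $\delta mk/4$. Given the unoriented lines and the sample, their contributions are zeros or independent fair signs. This has probability at most $e^{-\delta^2mk/32}$.

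For large $m$, the second case thus also has probability at most $p^k$. Summing over $\mathcal T'$, $\mathcal T$ and $j$, and using Eq. (S13), we obtain for small $p$

$$\mathbb P(\text{failure})\le2p+\sum_{j\ge0}\big(4C_K\sqrt p\big)^{2^j}\le C_K\sqrt p . \tag{S21}$$

### C. Derivation of Eq. (3)

If there is no failure, the whole torus during $n_*$ consecutive epochs is covered by good cubes of level $J$. Every bad cell there lies in a bad cube whose parent is good. The fraction of bad cells is therefore at most $C\sum_iK_i^{-3}\le CK^{-3}$.

In a good cell, the initial fraction of type $\circ$ is at most $\delta$. By Eq. (S1), the particle number of a square has second moment at most $CR^4$. Averaging over the epochs and applying the Cauchy-Schwarz inequality to the bad cells gives

$$\langle N_\perp\rangle\le\delta N+CN_s\big(K^{-3}+C_K\sqrt p\big)^{1/2}.$$

Since $N\ge4\rho_0N_s$, we can choose $\delta$, then $K$, then $p$ to make this at most $\epsilon N$. The subsequent choices of $m$, $L$ and $U_2^*$ do not involve the lattice size.

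The expectation is taken in a mixture of ground states of $H$, so at least one ground state $\Phi$ obeys the same bound. Finally, use a ground state of $\mathcal H$ as a trial state for $H$. Equation (S1) gives

$$\langle\Phi|\mathcal H|\Phi\rangle\le E_h\le E_0+ChR^2,$$

which completes the proof of Eq. (3).

## V. Upper bound on the tower of states

In this section, constants may depend on all the parameters except $N_s$ and $S$. The argument is variational, in the spirit of Ref. [20].

We use the theorem of Katsura and Tasaki [2]: for $U_2>0$ and $N-S$ even, the lowest state with $N$ particles and $S^z_{\rm tot}=S\ge0$ has total spin $S$. Every multiplet of spin at least $S$ meets this sector, so $E(S)$ is the lowest energy among all such multiplets.

Since $\mathcal H-E_0$ is nonnegative and commutes with the total spin, it suffices to find a state with two properties. Its excess energy must be at most $C(1+S^2/N_s)$, and its weight on spins at least $S$ must be bounded below.

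If this weight is at least $\epsilon$ in $\Phi$, we use $\Phi$ itself. Otherwise, let $\Phi_1$ be the normalized projection of $\Phi$ onto spins below $S$. Its excess energy is bounded, and $\|\Phi_1-\Phi\|^2\le2\epsilon$.

Let $X$, $\mathcal J$ and $Z$ be the sums over particles of the three Pauli matrices acting on $|3\rangle,|2\rangle$. Then $Z=N_3-N_2$, and $\mathcal J$ is a component of the total spin, up to a sign. For $\epsilon\le10^{-4}$,

$$\langle\Phi_1|Z|\Phi_1\rangle\ge N/2,\qquad\|\mathcal J\Phi_1\|\le S.$$

Consider $\Phi_\pm=e^{\pm i\lambda X}\Phi_1$, with $0\le\lambda\le\pi/4$ and $\sin2\lambda=8S/N$. Conjugation transforms $\mathcal J$ into $\mathcal J\cos2\lambda\pm Z\sin2\lambda$. In either state,

$$|\langle\mathcal J\rangle|\ge3S,\qquad\langle\mathcal J^2\rangle\le81S^2 .$$

By the Cauchy-Schwarz inequality, $|\mathcal J|\ge S$ has probability at least $4/81$. The weight on total spins at least $S$ is therefore at least $4/81$.

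The operator $X$ commutes with all the densities and with every term of $\mathcal H$ except the $Q_{ij}$. The first-order energy changes of $\Phi_+$ and $\Phi_-$ cancel in their average. By Eq. (S1) at zero field, one of these states has an energy exceeding that of $\Phi_1$ by at most

$$C\lambda^2\sum_x\langle n_x^2\rangle\le C\lambda^2N_s\le CS^2/N_s .$$

This proves Eq. (5).
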